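# Uniform estimates for $\bar\partial$ on convex domains: true in dimension two, false in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the equation $\bar\partial u=f$, for $(0,1)$-forms $f$, can be solved with sup-norm estimates on every bounded convex domain in $\mathbb C^2$. No boundary regularity is needed. The solution is given by a weighted Koppelman formula and is bounded on every $L^p$, $1\le p\le\infty$. In each dimension $n\ge3$ we construct a smoothly bounded convex domain on which sup-norm estimates fail. They also fail on every irreducible bounded symmetric domain of rank at least two. This answers questions of Fornæss–Kim and Henkin–Leiterer and proves a conjecture of Sergeev.

## 1. Introduction

We say that *uniform estimates hold* on a bounded domain $D\subset\mathbb C^n$ if every bounded $\bar\partial$-closed $(0,1)$-form $f$ equals $\bar\partial u$ for some $u$ with $\|u\|_\infty\le C_D\|f\|_\infty$. Forms are measured in the Euclidean norm, and derivatives are distributional.

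### Previous results

Uniform estimates hold on strongly pseudoconvex domains, by the classical theorems of Henkin and Grauert–Lieb. They can fail on smooth pseudoconvex domains, as shown by Sibony [17] and Berndtsson [2]. Du [7] recently gave real-analytic counterexamples for $n\geq3$. These examples do not decide the convex case, where the best results were as follows.

* Uniform estimates hold on smooth convex domains of finite type (Diederich–Fischer–Fornæss [5], Cumenge [4]) and on polydiscs (Yuan [19], Li [14]).
* On general smooth convex domains in $\mathbb C^2$, Polking [15] proved $L^p$ estimates for $1<p<\infty$, and Range [16] proved Hölder and BMO estimates.
* Uniform estimates hold on special classes of infinite type domains in $\mathbb C^2$ (Verdera [18], Fornæss–Lee–Zhang [9], Khanh [13], Ha–Khanh–Raich [11]).

The problem for smooth convex domains of infinite type is stated as open in [9]. Fornæss and Kim [8, Problem 3] asked whether uniform estimates hold on all bounded convex domains in $\mathbb C^2$ with $C^1$ boundary; see also [7].

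Henkin and Leiterer [12, p. 200] asked the same question for the classical Cartan domains of rank at least two. Sergeev conjectured that the answer is negative for the Lie balls of dimension at least three. See Dong–Li–Treuer [6] for both problems, and for uniform estimates under stronger hypotheses on $f$.

### New results

**Theorem A.** Let $D\subset\mathbb C^2$ be a convex domain with $B(0,c_0)\subset D\subset B(0,1)$. There is a linear integral operator $T$ such that $\bar\partial Tf=f$ for every $\bar\partial$-closed $(0,1)$-form $f\in L^1(D)$, and
$$\|Tf\|_{L^p(D)}\le C\|f\|_{L^p(D)},\qquad 1\le p\le\infty .$$
The constant $C$ depends only on $c_0$.

After translation and dilation, this covers every bounded convex domain in $\mathbb C^2$.

**Theorem B.** For each $n\ge3$ there is a bounded convex domain $D\subset\mathbb C^n$ with $C^\infty$ boundary, strongly convex away from one boundary point, with the following properties.

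1. Some $\bar\partial$-closed $(0,1)$-form, continuous on $\overline D$, has no bounded solution.
2. For each $p\in[60,\infty)$, some $\bar\partial$-closed $(0,1)$-form in $L^p(D)$ has no solution in $L^p(D)$.

**Theorem C.** Let $D$ be an irreducible bounded symmetric domain of rank at least two, in its standard convex realization. Then some $\bar\partial$-closed $(0,1)$-form, continuous on $\overline D$, has no bounded solution.

We have not tried to optimize the exponent $60$.

### Method

We use the calculus of weights of Berndtsson–Andersson [3] and Andersson [1], following the approach of Götmark–Samuelsson–Seppänen [10] on Grassmannians. One constructs elementary weights from the geometry, takes determinants and powers, and inserts the result in a Koppelman formula.

Our weight has two factors. One comes from averaged supporting hyperplanes. The other replaces the determinant weight of [10] by an average of products of two affine quotients. The coefficients of this average vary slowly wherever the radius of the largest analytic disc varies slowly. This prevents logarithmic divergences near flat parts of the boundary.

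The essential use of dimension two is in Lemma 3, which limits the number of essentially different discs that approach a given point. In dimension three there can be arbitrarily many such discs, and this produces the counterexamples.

## 2. Geometry of convex domains in $\mathbb C^2$

In Sections 2–4, $D$ is as in Theorem A. Constants in $\lesssim$ and $\approx$ depend only on $c_0$ and on an absolute integer $m$ fixed in Section 4. Exponents written $O(1)$ are absolute and independent of $m$.

### 2.1. Local norms

Let $\mathcal A$ be the set of real affine functions that are positive on $D$. For $\ell\in\mathcal A$, write $\ell(z)-\ell(\zeta)=\operatorname{Re}\ell'(z-\zeta)$, where $\ell'$ is a complex linear functional (a *covector*). For $\zeta\in D$ put
$$\|v\|_\zeta=\sup_{\ell\in\mathcal A}\frac{|\ell'(v)|}{\ell(\zeta)},$$
and let $\|\cdot\|^*_\zeta$ be the dual norm. For $|v|=1$, the number $1/\|v\|_\zeta$ is the radius of the largest complex disc in $D$ with center $\zeta$ and direction $v$. Define $\delta$ and $r$ by
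$$\frac1{\delta(\zeta)}=\max_{|v|=1}\|v\|_\zeta,\qquad \frac1{r(\zeta)}=\min_{|v|=1}\|v\|_\zeta .$$
Then $\delta$ is the distance to $\partial D$, it is concave, and $\delta\le r\le1$.

For $P,\zeta\in D$ and $\ell\in\mathcal A$ we have
$$|\ell(P)-\ell(\zeta)|\le\|P-\zeta\|_\zeta\,\ell(\zeta).\tag{2.1}$$
If $\ell(P)\le C\ell(\zeta)$ for all $\ell\in\mathcal A$, then
$$\|\cdot\|_\zeta\le C\|\cdot\|_P,\qquad \delta(P)\le C\delta(\zeta),\qquad r(P)\le Cr(\zeta).\tag{2.2}$$
In particular $r$ is continuous. Moreover, the norms at $P$ and $\zeta$ agree within a factor $2$ when $\|P-\zeta\|_\zeta\le\frac12$.

**Lemma 1.** Fix $\zeta\in D$ and write $\delta=\delta(\zeta)$, $r=r(\zeta)$.

(a) If a covector $\nu$ satisfies $|\nu|\approx1$ and $\|\nu\|_\zeta^*\lesssim\delta$, then $\|v\|_\zeta\approx|\nu(v)|/\delta+|v|/r$. The unit ball of $\|\cdot\|_\zeta$ has volume $\approx r^2\delta^2$.

(b) Any two covectors satisfy $|\xi\wedge\xi'|\lesssim\|\xi\|^*_\zeta\|\xi'\|^*_\zeta/(r\delta)$.

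(c) There are covectors $a,b$ such that $\operatorname{Re}a(z-\zeta)>-1$ and $\operatorname{Re}b(z-\zeta)>-1$ for $z\in D$, and
$$\max(|a(v)|,|b(v)|)\le\|v\|_\zeta\le|a(v)|+|b(v)|.$$

*Proof.* Choose an orthonormal basis $e_1,e_2$ with $\|e_1\|_\zeta=1/r$. Since $\|e_2\|_\zeta\le1/\delta$, (b) follows.

The lower bound for $\|v\|_\zeta$ in (a) is immediate. For the upper bound, note that $|\nu(e_1)|\lesssim\delta/r$. If $|\nu(e_1)|\ge|\nu|/2$, then $r\approx\delta$ and the bound is trivial. Otherwise $|\nu(e_2)|\ge|\nu|/2$. Then $v=v_1e_1+v_2e_2$ satisfies $|v_2|\lesssim|\nu(v)|+|v|\delta/r$, which gives the bound. For the volume, take $\nu=\ell'$, where $\ell\in\mathcal A$ has $|\ell'|=1$ and $\ell(\zeta)=\delta$.

For (c) we use Auerbach's argument. Choose $a,b$ maximizing $|a\wedge b|$ in the compact spanning set $\{\ell'/\ell(\zeta):\ell\in\mathcal A\}$. By Cramer's rule, every element of this set is a combination of $a$ and $b$ with coefficients of modulus at most $1$. ∎

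### 2.2. Two sums over Whitney balls

Choose a maximal disjoint family of balls $B(y_i,\delta_i/20)$, where $y_i\in D$ and $\delta_i=\delta(y_i)$. The balls $B(y_i,\delta_i/4)$ cover $D$, and the balls $B_i=B(y_i,\delta_i/2)$ have bounded overlap. Fix a partition of unity $\varphi_i\in C_c^\infty(B_i)$ with $|d\varphi_i|\lesssim1/\delta_i$. Put $r_i=r(y_i)$ and
$$\lambda_i(z)=\frac1{|B_i|}\int_{B_i}\bigl[\delta(y)+\nabla\delta(y)\cdot(z-y)\bigr]dV(y),\qquad o_i=\delta_i+\operatorname*{osc}_{B_i}\frac1r .$$
By concavity $\lambda_i\ge\delta$ on $D$, so $\lambda_i\in\mathcal A$. Also $|\lambda_i'|\le1$, and $\lambda_i\approx\delta_i$ on $B_i$.

For $P\in D$ and $K\ge1$ let
$$I_K(P)=\{i:\ |y_i-P|\le K\delta_i\}.$$
These indices satisfy $\delta(P)\le(K+1)\delta_i$. There are $O(K^4)$ of them for each dyadic size of $\delta_i$, so the set is finite.

**Lemma 2.** For $P\in D$ and $K\ge1$,
$$\text{(a)}\ \sum_{i\in I_K(P)}\frac{\lambda_i(P)}{\delta_i}\lesssim K^5,\qquad\qquad \text{(b)}\ \sum_{i\in I_K(P)}o_i\lesssim\frac{K^{O(1)}}{r(P)}.$$

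*Proof.* (a) Let $H(y)=\delta(y)+\nabla\delta(y)\cdot(P-y)\geq 0$. If $y\in B_i$ and $i\in I_K(P)$, then $|y-P|+\delta(P)\le4K\delta_i$. Hence the sum is at most
$$CK^5\int_D\frac{H(y)\,dV(y)}{(|y-P|+\delta(P))^5}.$$
Put $t_0=\delta(P)/2$. On $B(P,t_0)$ we have $H\le2\delta(P)$, so this ball contributes $O(1)$ to the integral. On almost every ray $y=P+te$ with $|e|=1$,
$$t^{-2}H(P+te)=-\frac{d}{dt}\,\frac{\delta(P+te)}{t}.$$
The integral of this from $t_0$ to the boundary is $\delta(P+t_0e)/t_0\le3$. Polar coordinates in $\mathbb R^4$ now give (a).

(b) The terms $\delta_i$ sum to $O(K^4)$, so it suffices to treat the oscillations. Let $L=6K$, and for dyadic $t$ put
$$S_t=\{y\in D:\ \delta(y)\ge t,\ |y-P|\le Lt\}.$$
If $i\in I_K(P)$ and $2t\le\delta_i<4t$, then $B_i\subset S_t$. We consider only the finitely many $t$ that arise in this way. Let $M_t$ and $m_t$ be the supremum and infimum of $1/r$ on $S_t$. By (2.1) and (2.2), $M_t\le2L/r(P)$. We must bound $\sum_t(M_t-m_t)$.

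Let $\mathcal E$ be a $\frac18$-net of $B(0,L+1)$ with $O(L^4)$ elements. For $e\in\mathcal E$ let $\tau_e=\sup\{\tau:P+\tau e\in D\}$. Set
$$\varepsilon_t=12L^2\sum_{e\in\mathcal E:\ \tau_e\ge t}\frac t{\tau_e}.$$
Summing geometric series gives $\sum_t\varepsilon_t\lesssim L^6$. We claim that
$$\ell(y')\le(1+\varepsilon_t)\ell(y)\quad\text{whenever }\ell\in\mathcal A,\ y\in S_t,\ |y'-P|\le t/4.\tag{2.3}$$

We may assume $\ell(y')>\ell(y)$ and $|\nabla\ell|=1$. Then $\ell(y)\ge t$, and so $\ell(P)\le2L\ell(y)$. Choose $e\in\mathcal E$ such that $P+te$ is within $t/8$ of $y-\frac34t\nabla\ell$. Then $P+te\in B(y,t)\subset D$, and
$$\ell(P+te)\le\ell(y)-\tfrac58t<\ell(y')-\tfrac58t\le\ell(P)-\tfrac38t .$$
Since $\ell$ is positive on $D$, it follows that $t\le\tau_e\le3\ell(P)\le6L\ell(y)$. Therefore
$$\frac{\ell(y')}{\ell(y)}-1\le\frac{2Lt}{\ell(y)}\le\frac{12L^2t}{\tau_e}\le\varepsilon_t,$$
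which proves (2.3).

If $t'\le t/(4L)$, then (2.2) and (2.3) give $M_t\le(1+\varepsilon_t)m_{t'}$. Thus
$$M_t-m_t\le(m_{t'}-m_t)+2L\varepsilon_t/r(P).$$
Split the scales into $O(\log L)$ decreasing sequences in which successive ratios are at most $1/(4L)$. In each sequence the differences $m_{t'}-m_t$ telescope, and the last scale contributes at most $2L/r(P)$. So $\sum_t(M_t-m_t)\lesssim L^7/r(P)$. Each scale accounts for $O(K^4)$ indices, and (b) follows. ∎

### 2.3. A covering lemma

For $z\in D$, $K\ge1$ and $R>0$, let
$$\Gamma=\Gamma(z,K,R)=\{\zeta\in D:\ \|z-\zeta\|_\zeta\le K,\ R\le r(\zeta)<2R\}.$$

**Lemma 3.** The set $\Gamma$ is covered by $O(K^6)$ sets of the form
$$\mathcal T=\{\zeta=P+xv+we\in\Gamma:\ x,w\in\mathbb C,\ \|xv\|_P\le\tfrac12,\ |w|\le CK^2\delta(\zeta)\},$$
where $P\in\Gamma$, the basis $v,e$ is orthonormal, and $\|v\|_P\approx1/R$.

*Proof.* For $\zeta\in\Gamma$ choose $\ell_\zeta\in\mathcal A$ with $\ell_\zeta(\zeta)=\delta(\zeta)$ such that $\nu_\zeta=\ell_\zeta'=(\nu_1,\nu_2)$ has length one. The unit vector $v_\zeta=(-\nu_2,\nu_1)$ spans the kernel of $\nu_\zeta$. By Lemma 1(a), $\|v_\zeta\|_\zeta\le C_1/R$ for a constant $C_1$. Since $|\nu_\zeta(\zeta-z)|\le K\delta(\zeta)$, orthogonal decomposition gives
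$$\zeta-z=c(\zeta)v_\zeta+O(K\delta(\zeta)),\qquad |c(\zeta)|\le|\zeta-z|\le2KR.$$

Let $\varepsilon=1/(2C_1)$. Divide $\Gamma$ into $O(K^6)$ classes, on each of which both $\zeta$ and $c(\zeta)$ vary by at most $\varepsilon R$. On $\Gamma$ we have $\delta\ge\delta(z)/(1+K)$. So each class contains a point $P$ with $\delta(P)\le2\delta(\zeta)$ for all $\zeta$ in that class.

Fix such a $\zeta$ and write $\delta=\delta(\zeta)$. By antisymmetry of the $2\times2$ determinant,
$$\omega:=\nu_\zeta(v_P)=-\nu_P(v_\zeta).$$
Consequently
$$\nu_\zeta(P-\zeta)=c(P)\omega+O(K\delta),\qquad \nu_P(\zeta-P)=-c(\zeta)\omega+O(K\delta).\tag{2.4}$$
Adding real parts, we get
$$\ell_\zeta(P)\le\ell_\zeta(P)+\ell_P(\zeta)\le\varepsilon R|\omega|+CK\delta .$$
On the other hand, $|\omega|\le\ell_\zeta(P)\|v_P\|_P\le C_1\ell_\zeta(P)/R$. These two inequalities give $R|\omega|\lesssim K\delta$. By (2.4), $|\nu_P(\zeta-P)|\lesssim K^2\delta$.

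Take $v=v_P$ and $e=\overline{\nu_P}$. Then $\zeta=P+xv+we$ with $|x|\le\varepsilon R$ and $w=\nu_P(\zeta-P)$, as required. ∎

## 3. The Koppelman formula

All forms are in the variable $\zeta\in D$, and $z\in D$ is a parameter. We identify covectors with $(1,0)$-forms and write
$$\eta=z-\zeta,\qquad t=\|\eta\|_\zeta,\qquad\delta=\delta(\zeta),\qquad r=r(\zeta),\qquad\|\cdot\|^*=\|\cdot\|^*_\zeta .$$
The letter $X$ denotes either of the derivatives $\partial/\partial\bar\zeta_j$, acting on coefficients.

Let $\iota$ be contraction with $\eta$, and let $\nabla_\eta=\iota-\bar\partial$. This is an antiderivation with square zero. As in [1, 10], a *weight* is a smooth form $g=g_0+g_1+g_2$, with $g_j$ of bidegree $(j,j)$, such that $\nabla_\eta g=0$ and $g_0=1$ at $\zeta=z$. Products of weights are weights. Every smooth $(1,0)$-form $q$ gives a weight
$$1-\nabla_\eta q=(1-q(\eta))+\bar\partial q .$$

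### 3.1. The first weight

Define
$$\Lambda_\zeta=\sum_i\varphi_i(\zeta)\lambda_i\in\mathcal A,\qquad s=\Lambda_\zeta',\qquad\tilde\delta=\Lambda_\zeta(\zeta),\qquad\Phi=s(\eta).$$
Since $\|\lambda_i'\|^*\le\lambda_i(\zeta)\approx\delta$ on $B_i$, we have
$$\tilde\delta\approx\delta,\quad\|s\|^*\lesssim\delta,\quad\|Xs\|^*\lesssim1,\quad|d\tilde\delta|\lesssim1,\quad|d_\zeta\Phi|\lesssim1+t.\tag{3.1}$$
Moreover,
$$t\approx|\Phi|/\delta+|\eta|/r.\tag{3.2}$$
For small $\delta$ this is Lemma 1(a), because $1\ge|s|\ge\Lambda_\zeta(0)-\Lambda_\zeta(\zeta)\ge c_0-C\delta$. For $\delta\gtrsim1$ it is trivial.

We have $\tilde\delta+\operatorname{Re}\Phi=\Lambda_\zeta(z)>0$, so $|2\tilde\delta+\Phi|\approx\delta+|\Phi|$. Put
$$q=\frac s{2\tilde\delta+\Phi},\qquad\alpha=1-\nabla_\eta q,\qquad \alpha_0=\frac{2\tilde\delta}{2\tilde\delta+\Phi}.$$
Then $\alpha$ is holomorphic in $z$, and
$$|\alpha_0|\lesssim(1+|\Phi|/\delta)^{-1},\qquad\|Xq\|^*\lesssim(1+t)/\delta.\tag{3.3}$$

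### 3.2. The second weight

Let $a_i,b_i$ be the covectors of Lemma 1(c) at $y_i$. The functions
$$A_i(z)=2+a_i(z-y_i),\qquad\tilde A_i(z)=2+b_i(z-y_i)$$
have real part greater than $1$ on $D$. Put
$$q_i=\frac{a_i}{A_i(z)}+\frac{A_i(\zeta)}{A_i(z)}\frac{b_i}{\tilde A_i(z)},\qquad G_i=1-q_i(\eta)=\frac{A_i(\zeta)\tilde A_i(\zeta)}{A_i(z)\tilde A_i(z)}.$$
Both are holomorphic in $(z,\zeta)$.

Let $J(\zeta)=I_{4/c_0}(\zeta)$. For $i\in J(\zeta)$ we have $\|\zeta-y_i\|_{y_i}\lesssim1$, and hence $\|\cdot\|_{y_i}\lesssim\|\cdot\|_\zeta$. Also $|A_i(z)\tilde A_i(z)|\gtrsim1+\|z-y_i\|_{y_i}$. Therefore, for $i\in J(\zeta)$,
$$\delta\lesssim\delta_i,\qquad r\lesssim r_i,\qquad\|q_i\|^*\lesssim1,\qquad|G_i|\lesssim(1+|\eta|/r_i)^{-1}.\tag{3.4}$$

Choose $\psi_i\in C_c^\infty(B(y_i,4\delta_i/c_0))$ equal to $1$ on $B(y_i,2\delta_i/c_0)$, with $0\le\psi_i\le1$ and $|d\psi_i|\lesssim1/\delta_i$. This family is locally finite on $D$. Define
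$$M=\sum_i\frac{o_i}{r_i}\psi_i .$$
We claim that
$$M(\zeta)\gtrsim r(\zeta)^{-2}.\tag{3.5}$$
Suppose $B_i$ contains a point $\tau\zeta$ with $0\le\tau\le1$. Then $(1-\tau)c_0\le\delta(\tau\zeta)\le\frac32\delta_i$. Hence $|\zeta-y_i|<2\delta_i/c_0$, and so $\psi_i(\zeta)=1$. The oscillation of $r^{-2}$ on $B_i$ is $\lesssim o_i/r_i$. If $0\in B_i$, we also have $r(0)^{-2}\lesssim\delta_i\le o_i/r_i$. Finally, $r(\zeta)^{-2}$ is at most $r(0)^{-2}$ plus the sum of the oscillations of $r^{-2}$ on the balls that meet $[0,\zeta]$. This proves (3.5).

Now set
$$\chi_i=\frac{o_i\psi_i}{r_iM},\qquad Q=\sum_i\chi_iq_i,\qquad\beta=1-\nabla_\eta Q,\qquad\beta_0=\sum_i\chi_iG_i .$$
The weight $\beta$ is holomorphic in $z$. By (3.5) and Lemma 2(b),
$$\sum_i\chi_ir_i\lesssim r^2\sum_{i\in J(\zeta)}o_i\lesssim r.$$
Together with (3.4), this gives
$$|\beta_0|\lesssim(1+|\eta|/r)^{-1}.\tag{3.6}$$
Since $Xq_i=0$, we also obtain from (3.4) and (3.5) that
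$$\|XQ\|^*\lesssim\sum_i|X\chi_i|\lesssim\frac\kappa\delta,\qquad\text{where}\quad\kappa(\zeta)=r\delta\sum_{i\in J(\zeta)}\frac{o_i}{\delta_i}.\tag{3.7}$$
By (3.4) and Lemma 2(b), $\kappa\lesssim1$.

Our weight is $g=(\alpha\wedge\beta)^m$, with $m\ge10$ to be chosen. By (3.2), (3.3) and (3.6), the function $W=\alpha_0\beta_0$ satisfies
$$|W|\lesssim(1+t)^{-1}.\tag{3.8}$$

### 3.3. The kernel

Fix a smooth function $\theta_0$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$. Let $\theta=\theta_0(|\Phi|/\tilde\delta)$. For $\zeta\ne z$ define
$$\sigma=(1-\theta)\frac s\Phi+\theta\sigma^0,\qquad \sigma^0=\sum_i\varphi_i\,\frac{\overline{a_i(\eta)}\,a_i+\overline{b_i(\eta)}\,b_i}{|a_i(\eta)|^2+|b_i(\eta)|^2}.$$
Then $\sigma(\eta)=1$. By Lemma 1(c), $\|\sigma^0\|^*\lesssim t^{-1}$ and $\|X\sigma^0\|^*\lesssim\delta^{-1}(t^{-1}+t^{-2})$.

On the support of $1-\theta$ we have $|\Phi|\gtrsim\delta$ and $t\gtrsim1$. There (3.1) gives $\|s/\Phi\|^*\lesssim1$ and $|X\theta|+\|X(s/\Phi)\|^*\lesssim(1+t)/\delta$. Thus
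$$\|\sigma\|^*\lesssim\frac{1+t}t,\qquad\|X\sigma\|^*\lesssim\frac{(1+t)^3}{\delta t^2}.\tag{3.9}$$

Let $\mathcal K$ be the part of bidegree $(2,1)$ of $g\wedge(\sigma+\sigma\wedge\bar\partial\sigma)$. Explicitly,
$$\mathcal K=W^m\sigma\wedge\bar\partial\sigma+mW^{m-1}(\beta_0\bar\partial q+\alpha_0\bar\partial Q)\wedge\sigma .$$
Define
$$Tf(z)=\frac1{4\pi^2}\int_Df\wedge\mathcal K(z,\cdot).$$

**Lemma 4.** For $\zeta\ne z$,
$$|\mathcal K|\lesssim\frac{(1+t)^{5-m}}{r\delta^2t^3}.\tag{3.10}$$
If $t\ge\frac12$, then also
$$|\mathcal K|\lesssim\frac{(1+t)^{2-m}}{r\delta^2}\,E,\qquad E=\frac{\Lambda_\zeta(z)}\delta+r|s\wedge\bar\partial s|+\kappa.\tag{3.11}$$

*Proof.* The bound (3.10) follows from Lemma 1(b), (3.3) and (3.6)–(3.9).

If $|\Phi|\le\tilde\delta/2$, then $\Lambda_\zeta(z)\ge\tilde\delta/2$. So $E\gtrsim1$, and (3.11) follows from (3.10).

If $|\Phi|>\tilde\delta/2$, then $\sigma=s/\Phi$ locally. Since $s\wedge s=0$,
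$$\sigma\wedge\bar\partial\sigma=\frac{s\wedge\bar\partial s}{\Phi^2},\qquad\sigma\wedge\bar\partial q=\frac{s\wedge\bar\partial s}{\Phi(2\tilde\delta+\Phi)}.$$
Both are $O(|s\wedge\bar\partial s|/\delta^2)$. Also $|\sigma\wedge\bar\partial Q|\lesssim\kappa/(r\delta^2)$ by (3.7) and Lemma 1(b). With (3.8), this gives (3.11). ∎

**Lemma 5.** If $u$ is smooth near $\overline D$, then $u-T\bar\partial u$ is holomorphic in $D$.

*Proof.* Work first where $\zeta\ne z$. From $\iota\sigma=1$ we get $\iota\bar\partial\sigma=0$. Since $\iota$ is injective on $(2,2)$-forms there, $(\bar\partial\sigma)^2=0$. Hence $\nabla_\eta(\sigma+\sigma\wedge\bar\partial\sigma)=1$. Multiplying by $g$ and taking the part of bidegree $(2,2)$ gives $\bar\partial\mathcal K=-g_2$. Therefore
$$d(u\mathcal K)=\bar\partial u\wedge\mathcal K-ug_2 .$$

The estimates above give $|g_2|\lesssim(1+t)^{4-m}/(r\delta^3)$. By (2.1) and (2.2), $1+t\ge\delta(z)/\delta(\zeta)$. So $\mathcal K$ and $g_2$ are $O(\delta(\zeta)^2)$ as $\zeta\to\partial D$, locally uniformly in $z$. Thus $\partial D$ contributes nothing in Stokes' theorem.

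Near $\zeta=z$ we have $\mathcal K=\sigma\wedge\bar\partial\sigma+O(|\eta|^{-2})$, and $\sigma\wedge\bar\partial\sigma=O(|\eta|^{-3})$. By the Cauchy–Fantappiè formula, the integral of $\sigma\wedge\bar\partial\sigma$ over a small sphere centered at $z$ is $(2\pi i)^2$. Stokes' theorem now yields
$$u(z)=T\bar\partial u(z)-\frac1{4\pi^2}\int_Du\,g_2(z,\cdot).$$
The last term is holomorphic in $z$. ∎

## 4. Proof of Theorem A

By Schur's test, the $L^p$ bounds follow once we show that the integrals of $|\mathcal K|$ in each variable are uniformly bounded.

For fixed $\zeta$, (3.10) and Lemma 1(a) give
$$\int_D|\mathcal K|\,dV(z)\lesssim\frac{r^2\delta^2}{r\delta^2}\int_0^\infty(1+t)^{5-m}dt\lesssim1.$$

Now fix $z$. Where $t\le\frac12$, the norms at $\zeta$ and $z$ are comparable, so the same calculation bounds the integral in $\zeta$ over this set. For the remaining region we prove
$$\int_{\Gamma(z,K,R)}\frac E{r\delta^2}\,dV(\zeta)\lesssim K^{O(1)}R.\tag{4.1}$$

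It suffices to integrate over one set $\mathcal T$ from Lemma 3. Write $L=CK^2\geq1$ for the constant in its definition. Fix $x$ with $\|xv\|_P\le\frac12$, and put
$$P_x=P+xv,\qquad\mathcal T_x=\{w\in\mathbb C:\ P_x+we\in\mathcal T\}.$$
By (2.1) and (2.2), $P_x\in D$, $r(P_x)\ge R/2$, and $\lambda_i(P)\le2\lambda_i(P_x)$ for all $i$. Since $P\in\Gamma$, it follows that
$$\lambda_i(z)\le(1+K)\lambda_i(P)\lesssim K\lambda_i(P_x),\qquad|\lambda_i'(v)|\le\lambda_i(P)\|v\|_P\lesssim\frac{\lambda_i(P_x)}R.\tag{4.2}$$

*The first two terms of $E$.* We have $|s|\le1$, $|Xs|\lesssim1/\delta$, and
$$|s\wedge Xs|\lesssim|s(v)|\,|Xs(e)|+|s(e)|\,|Xs(v)|.$$
So at $\zeta=P_x+we\in\mathcal T$, (4.2) gives
$$\frac{\Lambda_\zeta(z)}\delta+r|s\wedge\bar\partial s|\lesssim K\sum_{i:\ \zeta\in B_i}\frac{\lambda_i(P_x)}{\delta_i}.$$
Because $|w|\le L\delta$, every index in this sum belongs to $I_{2L}(P_x)$. Each $B_i$ meets the line $P_x+\mathbb Ce$ in a set of area $O(\delta_i^2)$. Lemma 2(a) therefore gives
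$$\int_{\mathcal T_x}\Bigl(\frac{\Lambda_\zeta(z)}\delta+r|s\wedge\bar\partial s|\Bigr)\frac{dA(w)}{\delta^2}\lesssim K\sum_{i\in I_{2L}(P_x)}\frac{\lambda_i(P_x)}{\delta_i}\lesssim K^{O(1)}.$$

*The term $\kappa$.* If $w\in\mathcal T_x$ and $i\in J(P_x+we)$, then $|w|\le L\delta\le CL\delta_i$. Hence $i\in I_{C'L}(P_x)$. Using $1/\delta\le L/|w|$ and Lemma 2(b), we obtain
$$\int_{\mathcal T_x}\kappa\,\frac{dA(w)}{\delta^2}\lesssim R\sum_{i\in I_{C'L}(P_x)}\frac{o_i}{\delta_i}\int_{|w|\le CL\delta_i}\frac L{|w|}\,dA(w)\lesssim RL^2\sum_{i\in I_{C'L}(P_x)}o_i\lesssim K^{O(1)}.$$

The variable $x$ ranges over a disc of radius at most $R$, and $r\approx R$ on $\mathcal T$. Integrating in $x$ proves (4.1).

Let $b$ be the absolute exponent in (4.1). It does not depend on $m$, since $E$ does not. Fix an integer $m\ge\max(10,b+3)$. Decompose $\{t>\frac12\}$ into the sets where $2^{j-1}<t\le2^j$ and $2^{-k}\le r<2^{1-k}$, with $j,k\ge0$. By (3.11) and (4.1),
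$$\int_{\{t>1/2\}}|\mathcal K|\,dV(\zeta)\lesssim\sum_{j,k\ge0}2^{j(b+2-m)}2^{-k}\lesssim1.$$
Thus $T$ is bounded on $L^p$, uniformly for $1\le p\le\infty$.

Finally, let $f\in L^1$ be $\bar\partial$-closed. By dilation and mollification, $f$ is an $L^1(D)$ limit of smooth closed forms $f_\nu$ defined on convex neighborhoods of $\overline D$. Each $f_\nu$ is $\bar\partial$ of a smooth function there, so $\bar\partial Tf_\nu=f_\nu$ by Lemma 5. Passing to the limit in $L^1$ gives $\bar\partial Tf=f$. ∎

## 5. Counterexamples in dimension at least three

As in Sibony's example [17], we cut off a meromorphic function and show that every holomorphic correction is large. Here the obstruction comes from many families of affine discs that are separated in their interiors but overlap along their edges.

### 5.1. A local obstruction

Write $y_j=\operatorname{Im}z_j$. For integers $N\ge2$ and $0\le k<N$, let
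$$\ell_k(z)=k^2z_1-2kNz_2+N^2z_3,\qquad\Pi_N=\{z\in\mathbb C^3:\ \operatorname{Im}\ell_k(z)>-2\text{ for all }k\}.$$
Let $H=\{\lambda\in\mathbb C:|\lambda|<2,\ \operatorname{Im}\lambda>0\}$. For $\lambda\in\overline H$ and $x=(x_2,x_3)\in[0,\pi]^2$, put
$$\gamma_k(\lambda,x)=\Bigl(\lambda,\ x_2+\frac kN\lambda,\ x_3+\frac{k^2}{N^2}\lambda\Bigr).$$
Then
$$\ell_j(\gamma_k(\lambda,x))=N^2x_3-2jNx_2+(k-j)^2\lambda.\tag{5.1}$$
Let $\Sigma_N$ be the union of the images of the maps $\gamma_k$, and let $U_N$ be its open $\frac1{10}N^{-2}$-neighborhood. Then
$$|z|<9\quad\text{and}\quad\operatorname{Im}\ell_k(z)>-\tfrac12\qquad(z\in U_N,\ 0\le k<N).\tag{5.2}$$

Fix $\chi\in C_c^\infty(\{|z_1-i|<\frac12\})$ equal to $1$ near $i$. Define
$$F_N=\sum_{k=0}^{N-1}e^{i\ell_k},\qquad f_N=\frac{F_N}{z_1-i}\,\bar\partial\chi(z_1).$$
The form $f_N$ is smooth and $\bar\partial$-closed on $\mathbb C^3$, and it is a multiple of $d\bar z_1$.

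**Lemma 6.** We have $|f_N|\le C$ on $\Pi_N$, with $C$ independent of $N$. However,
$$\mu_N:=\inf\{\|u\|_{L^{60}(U_N)}:\ \bar\partial u=f_N\text{ on }U_N\}\longrightarrow\infty .$$

*Proof.* Let $z\in\Pi_N$ with $z_1\in\operatorname{supp}\chi$. The function $k\mapsto\operatorname{Im}\ell_k(z)$ is quadratic with leading coefficient $y_1\ge\frac12$. Suppose its minimum over $\{0,\dots,N-1\}$ is attained at $k_0$. Then $\operatorname{Im}\ell_{k_0\pm j}\ge-2+j(j-1)/2$ for all indices in this range. So $|F_N(z)|\le C$, which proves the first assertion.

Suppose $\bar\partial u=f_N$ on $U_N$. Then $u$ is smooth, and
$$h=\chi F_N-(z_1-i)u$$
is holomorphic on $U_N$ and equals $F_N$ where $z_1=i$. Let $S=\max_{\Sigma_N}|h|$. The submean inequality on balls of volume $\approx N^{-12}$ gives
$$S\le CN^{1/5}\bigl(1+\|u\|_{L^{60}(U_N)}\bigr).\tag{5.3}$$

Define
$$h_k(\lambda)=\frac1{\pi^2}\int_{[0,\pi]^2}h(\gamma_k(\lambda,x))\,e^{-i(N^2x_3-2kNx_2)}\,dx.$$
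These functions are holomorphic near $\overline H$, and $|h_k|\le S$ on $\overline H$. By (5.1) and orthogonality in $x_2$, we have $h_k(i)=1$.

Now let $\lambda\in[-2,2]$ be real. Let $R_k\subset\mathbb R^2$ be the square $[0,\pi]^2+(k\lambda/N,k^2\lambda/N^2)$, and put $e_k=e^{i\ell_k(\lambda,\cdot)}\mathbf 1_{R_k}$. Then $h_k(\lambda)=\pi^{-2}\langle h(\lambda,\cdot),e_k\rangle$ in $L^2(\bigcup_jR_j)$, and this union has uniformly bounded area. Integrating over the rectangle $R_j\cap R_k$ gives
$$|\langle e_j,e_k\rangle|\le\frac\pi{N|j-k|}\qquad(j\ne k).$$
So the Gram matrix of the $e_k$ has norm at most $\pi^2+\pi$. It follows that
$$\sum_k|h_k(\lambda)|^2\le CS^2\qquad(-2\le\lambda\le2).\tag{5.4}$$

Let $\omega$ be harmonic measure for $H$ at $i$. The diameter $[-2,2]$ has measure
$$\omega_0=\tfrac4\pi\arctan2-1=0.409\ldots>\tfrac25 .$$
We use subharmonicity of $\log|h_k|$. On the diameter we apply (5.4) and the arithmetic–geometric mean inequality, and on the arc we use $|h_k|\le S$. This gives
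$$0=\frac1N\sum_k\log|h_k(i)|\le\int_{\partial H}\frac1N\sum_k\log|h_k|\,d\omega\le\log S+\frac{\omega_0}2\log\frac CN .$$
Thus $S\ge cN^{\omega_0/2}$. Since $\omega_0/2>1/5$, (5.3) shows that $\mu_N\to\infty$. ∎

We will also use a standard consequence of the open mapping theorem. Let $Y$ be the Banach space of $\bar\partial$-closed $(0,1)$-forms with coefficients in $L^p(D)$, or in $C(\overline D)$ when $p=\infty$. The space $\{u\in L^p:\bar\partial u\in Y\}$ is complete in the graph norm. So if every $f\in Y$ has an $L^p$ solution, then solutions can be chosen with $\|u\|_p\le C\|f\|_p$. It therefore suffices to disprove this estimate on $Y$.

### 5.2. Proof of Theorem B

**The domain.** Let
$$\phi_N(y_1,y_2)=\max_{0\le k<N}\Bigl(\frac{2k}Ny_2-\frac{k^2}{N^2}y_1\Bigr).$$
Then $\min_k\operatorname{Im}\ell_k=N^2(y_3-\phi_N)$. The function $\phi_N$ is convex and nonnegative, and it vanishes within distance $\frac12$ of $(0,-1)$. Mollifying it with a radial kernel gives a smooth convex function $\tilde\phi_N$ such that
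$$\phi_N\le\tilde\phi_N\le\phi_N+\tfrac14N^{-2},$$
and such that $\tilde\phi_N=0$ within distance $\frac14$ of $(0,-1)$.

Let $\vartheta$ be a smooth convex function on $\mathbb R$ with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta'>0$ on $(0,\infty)$. For $\nu\ge1$ put $t_\nu=100^{-\nu}$. By Lemma 6 we can choose $N_\nu$ with $\mu_{N_\nu}\ge\nu t_\nu^{-2n}$. On $\mathbb C^n$ define
$$\rho_\nu(z)=\tilde\phi_{N_\nu}\Bigl(\frac{y_1}{t_\nu},\frac{y_2}{t_\nu}-1\Bigr)+\vartheta(|z|^2-400t_\nu^2).$$
This function is smooth, convex and nonnegative. It vanishes for $|z|\le t_\nu/4$, and in particular for $|z|\le20t_{\nu+1}$.

Choose $0<\varepsilon_\nu\le t_\nu$ decreasing so fast that $\sum\varepsilon_\nu\rho_\nu$ converges in $C^\infty$ on compact sets and, for every $\nu$,
$$\sum_{j>\nu}\varepsilon_j\rho_j\le\tfrac14\varepsilon_\nu N_\nu^{-2}\quad\text{on the unit ball}.$$
Set
$$\rho=-y_3+\sum_{\nu\ge1}\varepsilon_\nu\rho_\nu,\qquad D=\{\rho<0\}.$$

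Write $z''=(z_4,\dots,z_n)$, omitting this variable if $n=3$. Define $\Psi_\nu:\mathbb C^n\to\mathbb C^3$ by
$$\Psi_\nu(z)=\Bigl(\frac{z_1}{t_\nu},\ \frac{z_2}{t_\nu}-i,\ \frac{z_3}{\varepsilon_\nu}-\frac i{N_\nu^2}\Bigr).$$
We claim that
$$\{z:\ \Psi_\nu(z)\in U_{N_\nu},\ |z''|<t_\nu\}\ \subset\ D\ \subset\ \Psi_\nu^{-1}(\Pi_{N_\nu}).\tag{5.5}$$

Abbreviate $\phi=\phi_{N_\nu}(y_1/t_\nu,y_2/t_\nu-1)$. On $D$ we have $y_3>\varepsilon_\nu\phi$, which gives the second inclusion. On the set on the left, (5.2) gives $|z|<20t_\nu$ and $y_3>\varepsilon_\nu(\phi+\frac12N_\nu^{-2})$. There all $\rho_j$ with $j<\nu$ vanish, and so does the second summand of $\rho_\nu$. Hence
$$\rho\le-y_3+\varepsilon_\nu\bigl(\phi+\tfrac14N_\nu^{-2}\bigr)+\tfrac14\varepsilon_\nu N_\nu^{-2}<0.$$
This proves (5.5).

In particular $D$ is nonempty. It is convex, and it is bounded because $\rho_1$ grows at least quadratically. Its boundary is smooth because a convex function has no critical points above its minimum. The real Hessian of $\rho$ is positive definite at every $z\ne0$, since $|z|>20t_\nu$ for some $\nu$. Thus $\partial D$ is strongly convex away from $0$.

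**The forms.** Let $w$ denote the coordinates in the target of $\Psi_\nu$, and put
$$\hat f_\nu=\Psi_\nu^*\Bigl(\frac{f_{N_\nu}}{w_3+3i}\Bigr).$$
This form is smooth and $\bar\partial$-closed near $\overline D$, since $y_3\ge0$ on $\overline D$. Because $f_{N_\nu}$ is a multiple of $d\bar w_1$, Lemma 6 and (5.5) give
$$|\hat f_\nu|\le Ct_\nu^{-1}(1+|z_3|/\varepsilon_\nu)^{-1}\quad\text{on }D.$$
So for $60\le p\le\infty$,
$$\|\hat f_\nu\|_{L^p(D)}\le Ct_\nu^{-1}\varepsilon_\nu^{2/p}.$$

Suppose $\bar\partial u=\hat f_\nu$ on $D$. Then $u$ is smooth. For each fixed $z''$ with $|z''|<t_\nu$, the function $(w_3+3i)u$ solves the equation of Lemma 6 on $U_{N_\nu}$. The sets $U_N$ have uniformly bounded volume. Hölder's inequality and a change of variables therefore give
$$\|u\|_{L^p(D)}\ge c\,(t_\nu^{2n-2}\varepsilon_\nu^2)^{1/p}\mu_{N_\nu}.$$
Hence
$$\frac{\|u\|_{L^p(D)}}{\|\hat f_\nu\|_{L^p(D)}}\ge c\,t_\nu^{2n}\mu_{N_\nu}\ge c\,\nu .$$
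Both parts of Theorem B now follow from the open mapping argument. ∎

### 5.3. Proof of Theorem C

First let $D_0$ be the domain of complex symmetric $2\times2$ matrices $W$ of operator norm less than $1$. Identify $z\in\mathbb C^3$ with the matrix
$$Z=\begin{pmatrix}z_1&z_2\\z_2&z_3\end{pmatrix},\qquad\text{so that}\quad\ell_k(z)=(k,-N)\,Z\,(k,-N)^{\mathsf T}.$$
The shifted Cayley transform
$$\Psi_N(W)=i(I+W)(I-W)^{-1}-iN^{-2}I$$
maps $D_0$ biholomorphically onto $\{Z:\operatorname{Im}Z>-N^{-2}I\}$. This set is contained in $\Pi_N$. It contains $U_N$, because $\operatorname{Im}Z$ is positive semidefinite on $\Sigma_N$.

We have $d\Psi_N=2i(I-W)^{-1}\,dW\,(I-W)^{-1}$. By Cramer's rule and Lemma 6, the $\bar\partial$-closed forms
$$\tilde f_N=\det(I-W)^3\,\Psi_N^*f_N$$
satisfy $|\tilde f_N|\le C|\det(I-W)|$. They are therefore uniformly bounded and extend continuously to $\overline{D_0}$.

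On $\Psi_N^{-1}(U_N)$ the matrices $(I-W)^{-1}$ are uniformly bounded, so $|\det(I-W)|\ge c$ there. If $\bar\partial u=\tilde f_N$, then $(u/\det(I-W)^3)\circ\Psi_N^{-1}$ solves the equation of Lemma 6. Thus $\|u\|_\infty\ge c\mu_N\to\infty$.

Now let $D$ be any irreducible bounded symmetric domain of rank at least two. We use the following standard structure theory [20]. The domain $D$ is the unit ball of a simple Hermitian Jordan triple. The Peirce $2$-projection associated with a tripotent of rank two is contractive. The unit ball of its range is irreducible, of tube type and of rank two, so it is linearly equivalent to a Lie ball
$$\{z\in\mathbb C^d:\ |z|<1,\ 2|z|^2<1+|z\cdot z|^2\},\qquad d\ge3.$$
The Lie ball is convex and invariant under sign changes of the coordinates. So the projection onto the first three coordinates retracts it onto the Lie ball in $\mathbb C^3$, which is linearly equivalent to $D_0$.

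Hence there are linear maps $j:D_0\to D$ and $\pi:D\to D_0$ with $\pi\circ j=\mathrm{id}$. For rectangular or symmetric matrices, one can take $\pi$ to be the symmetrized upper left $2\times2$ block.

The forms $\pi^*\tilde f_N$ are $\bar\partial$-closed, smooth in $D$, continuous on $\overline D$, and uniformly bounded. If $\bar\partial u=\pi^*\tilde f_N$, then $u$ is smooth and $\bar\partial(u\circ j)=\tilde f_N$. Therefore $\|u\|_\infty\ge c\mu_N\to\infty$. The open mapping argument completes the proof. ∎
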